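\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,framed}
\usepackage[margin=1.25in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumptions}[theorem]{Assumptions}
\theoremstyle{definition}
\newtheorem{algor}{Algorithm}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Bub}{\mathsf{B}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\gh}{\mathfrak{g}}
\newcommand{\ti}{\tau_{\rm int}}
\newcommand{\trel}{t_{\rm rel}}

\begin{document}
\title{\textbf{Critical slowing down of the Swendsen--Wang sampler\\ above four dimensions}}
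\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract} The Swendsen--Wang algorithm is a two-component Gibbs sampler for the Ising model, designed to reduce critical slowing down. On the complete graph with $n$ vertices it needs order $n^{1/4}$ steps at the critical temperature, and the same behaviour has long been predicted for high-dimensional lattices. On these lattices the best available lower bound on the relaxation time, due to Li and Sokal, is of constant order. We prove the predicted lower bound, up to logarithmic factors, in every dimension $d\geq6$: for the critical nearest-neighbour model on the torus of even side $L$, the relaxation time is at least $L^{d/4}/(\log L)^{C}$. In dimension five it is at least $L^{5/12}/(\log L)^C$. The same bounds hold for the integrated autocorrelation times of the energy and of the squared magnetization. The mechanism is the one which makes centered Gibbs samplers fail in hierarchical inverse problems: an amplitude which stays random under the target is almost determined by each of the two components. We establish this through a non-centered description of the bond update and a Harnack inequality for spin correlations.

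\section{Introduction}\label{sec:int}

We consider the problem of sampling the ferromagnetic Ising model on the torus $\T=(\Z/L\Z)^d$, which has $n=L^d$ sites. A configuration $\sigma\in\{-1,1\}^{\T}$ has probability proportional to $\exp(\beta\En(\sigma))$, where
\[
\En(\sigma)=\sum_{uv}\sigma_u\sigma_v
\]
is a sum over nearest-neighbour edges. We call $\En$ the energy and $M=\sum_x\sigma_x$ the magnetization. We are interested in the regime where $L$ is large and $\beta$ is the critical value $\beta_c$ of the model on $\Z^d$.

The algorithm of Swendsen and Wang \cite{SW87} augments the spins by a random set of bonds $\omega$, and alternates between draws of $\omega|\sigma$ and $\sigma|\omega$, \cite{ES88}. In practice it is far faster near $\beta_c$ than single-site methods. It is nevertheless believed to slow down like a power of $L$, at least for $d\geq3$. The one general result in this direction is the bound of Li and Sokal \cite{LS89}, by which the relaxation time is at least a multiple of the specific heat $\Var(\En)/n$. This gives $\log L$ in two dimensions. Above four dimensions the specific heat is bounded, \cite{So79}, and the bound gives only a constant.

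Much more is known in the absence of lattice geometry. On the complete graph, the order $n^{1/4}$ was predicted in \cite{RTK89} and proved for the mixing time in \cite{LNNP14}. A polynomial lower bound on sparse graphs at the tree threshold was obtained recently in \cite[Appendix B]{Mi26}. In the other direction, the mixing time is polynomial on every graph, \cite{GJ18}, and is conjectured to be $\mathcal O(n^{1/4})$, see \cite{BCV20}. Ossola and Sokal \cite{OS04} single out as the central open problem for this algorithm the identification of a mechanism of slowing down beyond that of Li and Sokal. They also record the presumption that lattices of dimension at least four behave like the complete graph. To our knowledge, no polynomial lower bound has been proved for the Ising model on a lattice of any dimension.

In this paper we prove such a bound for every $d\geq5$. For $L$ even and $\beta=\beta_c$, the relaxation time satisfies
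\begin{equation}\label{eq:main}
\trel\geq \frac{c\,L^{d/4}}{(\log L)^{C}}\quad(d\geq6),\qquad\qquad
\trel\geq \frac{c\,L^{5/12}}{(\log L)^{C}}\quad(d=5).
\end{equation}
For $d\geq6$ this is the complete-graph exponent, and the largest one compatible with the conjecture above. We prove lower bounds only.

Our approach comes from the analysis of hierarchical inverse problems by Agapiou, Bardsley, Papaspiliopoulos and Stuart \cite{ABPS14}. They observed that the amplitude of a Gaussian prior is an almost sure property of the unknown field, while it remains random under the posterior. The centered Gibbs sampler is therefore reducible in the continuum limit, and they quantified its deterioration through the size of one step of the amplitude. Their remedy is a non-centered parametrization in the sense of \cite{PRS07}, in which the two components are a priori independent.

We use both parts of this idea, and now describe informally how. The amplitude in our setting is $|M|/n^{3/4}$, which has fluctuations of order one at criticality. Given $\omega$, the magnetization is a sum of cluster sizes with independent random signs. If one cluster dominates this sum, then the amplitude is almost a function of $\omega$ as well as of $\sigma$, and neither update can move it far. So we need to show that, once a cluster $A$ of size about $n^{3/4}$ is present, the magnetization outside $A$ has small variance. The non-centered description of the bonds shows that the sum of the spins \emph{adjacent} to $A$ has variance at most of order $|A|$. Since $A$ is evenly spread over the torus, we can pass from the adjacent spins to all the spins outside $A$ at the cost of a factor $(n/|A|)^2$, up to logarithms, when $d\geq6$. The resulting variance is $n^2/|A|\approx n^{5/4}$, to be compared with the equilibrium variance $n^{3/2}$ of $|M|$. The ratio is $n^{1/4}$.

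Several tools are borrowed. The exploration martingale in Lemma \ref{lem:mart} goes back to Aizenman, Kesten and Newman \cite{AKN87}, and a version of it was used for the Ising model by Hutchcroft \cite{Hu23}. Our Harnack inequality rests on a moment bound of Aizenman and Duminil-Copin \cite{ADC21}. The static estimates come from \cite{AF86,DP25,LPS24}, and Lemma \ref{lem:cover} adapts the unfolding argument of Liu, Panis and Slade \cite{LPS24} to a magnetic field. The special role of dimension six for the clusters was predicted in \cite{CCMS99} and established for one-arm probabilities in \cite{EGPS25}.

\subsection{Notation}
Throughout, $d\geq5$ and $L$ is even and sufficiently large. We write $|x-y|$ for the $\ell^\infty$ distance and $B_\rho(x)$ for the closed ball of radius $\rho$. Ising expectations are denoted by $\langle\cdot\rangle$, and
\[
G(x,y)=\langle\sigma_x\sigma_y\rangle,\qquad \chi=\sum_yG(0,y),\qquad \Bub=\sum_yG(0,y)^2 .
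\]
For $U\subset\T$, let $G_U$ be the two-point function of the model on the subgraph induced by $U$, extended by zero outside $U\times U$. For $A\subset\T$ we set $K_A=G_{\T\setminus A}$, and let $b_A(y)$ be the number of neighbours of $y$ in $A$. We view $K_A$ as a symmetric matrix, and write $\one$ for the vector of ones and $u\cdot v$ for the Euclidean inner product.

Constants $c,C>0$ do not depend on $L$ and may change from line to line. We write $a\lesssim b$ if $a\leq Cb$, and $a\lessapprox b$ if $a\leq C(\log n)^Cb$.

\subsection{Correlation inequalities}
We use Griffiths' inequalities, by which correlations are nonnegative and increase with the couplings and with the graph. We also use the following classical results.
\begin{enumerate}
\item[-] \emph{Lebowitz inequality} \cite{Le74}. On any finite ferromagnetic graph in zero field,
\begin{equation}\label{eq:leb}
\Cov(\sigma_x\sigma_y,\sigma_u\sigma_v)\leq \langle\sigma_x\sigma_u\rangle\langle\sigma_y\sigma_v\rangle+\langle\sigma_x\sigma_v\rangle\langle\sigma_y\sigma_u\rangle .
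\end{equation}
On $\T$, summation over edges and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:leb2}
\partial_\beta\chi\leq2d\chi^2,\qquad \partial_\beta G(x,y)\leq 2d\Bub,\qquad \Var(\En)\leq2d^2n\Bub .
\end{equation}
\item[-] \emph{Simon--Lieb inequality} \cite{Si80,Li80}, in the edge form of \cite{DT16}. If $U\subset H\subset\T$, $w\in U$ and $z\in H\setminus U$, then
\begin{equation}\label{eq:sl}
G_H(w,z)\leq\beta\sum_{x\in U,\ v\in H\setminus U,\ x\sim v}G_U(w,x)\,G_H(v,z).
\end{equation}
\item[-] \emph{Gaussian domination} \cite{FSS76}. Let $\Delta$ be the graph Laplacian of $\T$. If $\sum_xv_x=0$, then
\begin{equation}\label{eq:gd}
\langle e^{v\cdot\sigma}\rangle\leq\exp\Big(\frac{v\cdot(-\Delta)^{-1}v}{2\beta}\Big).
\end{equation}
In particular $\widehat G(k)\lesssim|k|^{-2}$ for nonzero frequencies $k\in(-\pi,\pi]^d$. This is where $L$ needs to be even.
\item[-] \emph{Aizenman--Graham inequality} \cite{AG83}; see \cite[Section 1.4]{LPS24} for the form on the torus. For $\beta$ in a compact subset of $(0,\infty)$ there is $c>0$ such that
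\begin{equation}\label{eq:ag}
\partial_\beta\chi\geq\frac{c\,\chi^2}{1+\Bub}\qquad\text{whenever }c\chi\geq\Bub .
\end{equation}
\end{enumerate}

\subsection{Paper structure}
Section \ref{sec:alg} describes the sampler and the measures of efficiency that we use. Section \ref{sec:main} contains three assumptions on the equilibrium model, followed by our main result. In section \ref{sec:ex} we prove that the assumptions hold at $\beta_c$ in every dimension $d\geq5$. Concluding remarks are in section \ref{sec:con}. The proof of the main result and the technical lemmas are in the Appendix, section \ref{sec:app}.

\section{Sampling algorithm}\label{sec:alg}

\subsection{Centered form}
Let $p=1-e^{-2\beta}$. The joint law of the spins $\sigma$ and the bonds $\omega\in\{0,1\}^{\rm edges}$ is
\begin{equation}\label{eq:es}
\Prob(\sigma,\omega)\propto\prod_{e=uv}\big((1-p)1_{\{\omega_e=0\}}+p\,1_{\{\omega_e=1\}}1_{\{\sigma_u=\sigma_v\}}\big),
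\end{equation}
and its $\sigma$-marginal is the Ising model, \cite{ES88}. An edge with $\omega_e=1$ is open, and the connected components of the open edges are the clusters. The Swendsen--Wang algorithm is the Gibbs sampler for (\ref{eq:es}).

\begin{framed}
\begin{algor}\label{alg:sw}{\ }
\begin{enumerate}
\item[0.] Choose $\sigma^{(0)}$ and let $k=0$.
\item[1.] Open each edge whose endpoints agree in $\sigma^{(k)}$ independently with probability $p$, and close all other edges.
\item[2.] Give each cluster an independent uniform sign, and call the result $\sigma^{(k+1)}$.
\item[3.] Increase $k$ by one and repeat from step 1.
\end{enumerate}
\end{algor}
\end{framed}

We list the clusters as $C_1,C_2,\dots$ in order of decreasing size, breaking ties by a fixed rule, and write $C(x)$ for the cluster of $x$. Let
\[
S=\sum_{j\geq1}|C_j|^2,\qquad W=\sum_{j\geq2}|C_j|^2 .
\]
Two consequences of (\ref{eq:es}) are used repeatedly. First, $G(x,y)=\Prob(y\in C(x))$, so that $\E|C(x)|=\chi$ and $\E S=\one\cdot G\one$. Second, closed edges contribute a constant factor. Hence, given $C(x)=A$, the spin $\sigma_x$ and the states of the edges touching $A$, the spins and bonds outside $A$ have the law (\ref{eq:es}) on $\T\setminus A$. We refer to this as the Markov property.

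\subsection{Non-centered description of the bonds}\label{ssec:nc}
Step 1 can be written as
\begin{equation}\label{eq:nc}
\omega_{uv}=\xi_{uv}\,1_{\{\sigma_u=\sigma_v\}},
\end{equation}
where the $\xi_e$ are independent Bernoulli$(p)$ variables, independent of $\sigma$. In \cite{ABPS14} a reparametrization of this kind leads to a better algorithm. Here we keep the algorithm and use the independence in (\ref{eq:nc}) to analyze it.

\subsection{Measures of efficiency}
Let $P$ be the transition operator of the $\sigma$-chain. It is irreducible, self-adjoint and nonnegative definite. Its Dirichlet form is half the expected squared jump in stationarity,
\[
\D(f)=\langle f\,(I-P)f\rangle=\E\Var(f|\omega).
\]
The relaxation time is $\trel=\sup_f\Var(f)/\D(f)$. The integrated autocorrelation time of a nonconstant observable $g$ is $\ti(g)=\frac12+\sum_{k\geq1}{\rm Corr}(g(\sigma^{(0)}),g(\sigma^{(k)}))$, computed in stationarity. With $\bar g=g-\langle g\rangle$, the spectral theorem and the Cauchy--Schwarz inequality give, for every nonconstant $f$,
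\begin{equation}\label{eq:var}
\trel\geq\ti(g)+\frac12=\frac{\langle\bar g\,(I-P)^{-1}\bar g\rangle}{\Var(g)}\geq\frac{\Cov(f,g)^2}{\Var(g)\,\D(f)} .
\end{equation}

\section{Theory}\label{sec:main}
We first isolate the properties of the equilibrium model that the analysis needs. We then state our result on the behaviour of Algorithm \ref{alg:sw} for large $L$.

\subsection{Assumptions}
Define
\[
s=\frac{n^{3/4}}{\log^3n},\qquad \ell=\big\lceil n^{1/(2d-4)}\log^3n\big\rceil,\qquad r=\lceil\ell\log^2n\rceil,\qquad
\kappa=\begin{cases}n^{1/6},&d=5,\\1,&d\geq6.\end{cases}
\]
Clusters with at least $s$ sites will turn out to be evenly spread on the length scale $\ell$. Note that $\ell^{d-2}\lessapprox n^{1/2}$, and that $r=o(L)$ because $n^{1/(2d-4)}\leq L^{5/6}$.

\begin{assumptions}\label{ass}
The inverse temperature $\beta=\beta(L)$ stays in a compact subset of $(0,\infty)$, and:
\begin{enumerate}
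\item[i)] $\chi\geq cn^{1/2}$, and $\langle e^{hM}\rangle\leq\exp(Cnh^{4/3})$ for all $h>0$;
\item[ii)] $G(x,y)\leq C\big((1+|x-y|)^{2-d}+n^{-1/2}\big)$ for all $x,y\in\T$;
\item[iii)] $G_{B_r(x)}(x,y)\geq c\ell^{2-d}$ whenever $|x-y|\leq5\ell$.
\end{enumerate}
\end{assumptions}

Summing (ii) and its square, and using $d>4$, we obtain
\begin{equation}\label{eq:chiB}
\chi\lesssim n^{1/2},\qquad\Bub\lesssim1 .
\end{equation}
Proposition \ref{prop:ex} below shows that the assumptions hold at $\beta_c$.

\subsection{Main result}
The central step is the following description of the clusters, proved in subsection \ref{ssec:lem}. Either all clusters are too small to produce a magnetization of order $n^{3/4}$, or the largest one accounts for almost all of $S$.

\begin{lemma}\label{lem:main}
Under Assumptions \ref{ass}:
\begin{enumerate}
\item[i)] there is an event $\mathcal G$, depending on $\omega$ only and with $\Prob(\mathcal G^c)\lesssim n^{-3}$, on which $S\lesssim n^{3/2}\log^2n$; on $\mathcal G\cap\{|C_1|<s\}$ we have $S\lesssim n^{3/2}/\log^2n$;
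\item[ii)] $\E\big[W\,1_{\{|C_1|\geq s\}}\big]\lessapprox\kappa\,n^{5/4}$.
\end{enumerate}
\end{lemma}

The conditional variance of $|M|$ given $\omega$ is at most $W$, so the lemma controls the steps of the amplitude. This leads to our main result.

\begin{theorem}\label{thm:main}
Let $d\geq5$ and $a\geq0$. There are $c,C>0$ such that the following holds for all sufficiently large even $L$ and all $\beta\in[\beta_c-aL^{-d/2},\beta_c]$. For Algorithm \ref{alg:sw}, each of $\trel$, $\ti(\En)$ and $\ti(M^2)$ is at least
\[
\frac{c\,L^{d/4}}{(\log L)^C}\quad\text{if }d\geq6,\qquad\qquad\frac{c\,L^{5/12}}{(\log L)^C}\quad\text{if }d=5 .
\]
More generally, these bounds hold whenever Assumptions \ref{ass} are satisfied.
\end{theorem}

\begin{remark}{\ }
\begin{enumerate}
\item[i)] The proof is in subsection \ref{ssec:thm}. The total variation mixing time is at least $(\trel-1)\log2$, \cite[Chapter 12]{LP17}, so it obeys the same bounds.
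\item[ii)] By (\ref{eq:leb2}) and (\ref{eq:chiB}) the specific heat is bounded. Hence in every dimension $d\geq5$ the Li--Sokal bound misses the autocorrelation time of the energy by a power of $L$.
\end{enumerate}
\end{remark}

The theorem has a direct meaning for simulation. The asymptotic variance of an average of $g$ over $k$ iterations is $2\ti(g)\Var(g)/k$. For $d\geq6$, one effectively independent measurement of the critical energy or squared magnetization therefore costs at least $L^{d/4-o(1)}$ iterations.

\section{The critical model satisfies the assumptions}\label{sec:ex}
Let $G^\infty_\beta$ be the two-point function on $\Z^d$. Let $m_\infty(\beta,h)$ be the magnetization per site of the plus state on $\Z^d$ when $h\sum_x\sigma_x$ is added to the exponent, and let $m_L(\beta,h)$ be the magnetization per site on $\T$. We use three known results for $d\geq5$.
\begin{enumerate}
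\item[a)] Aizenman and Fern\'andez \cite{AF86}: $m_\infty(\beta_c,h)\leq Ch^{1/3}$ for all $h>0$.
\item[b)] Duminil-Copin and Panis \cite{DP25}, in the form quoted in \cite[Section 1.1]{LPS24}: there are $c_0,C_0>0$ such that for $\beta\leq\beta_c$,
\begin{align*}
G^\infty_\beta(0,x)&\leq C_0(1\vee|x|)^{2-d}e^{-c_0(\beta_c-\beta)^{1/2}|x|}&&\text{for all }x,\\
G^\infty_\beta(0,x)&\geq c_0(1\vee|x|)^{2-d}&&\text{for }|x|\leq c_0(\beta_c-\beta)^{-1/2}.
\end{align*}
\item[c)] Liu, Panis and Slade \cite[Theorem 1.1 and Corollary 1.3]{LPS24}, combined with the susceptibility bound of \cite{Ai82}: for $\beta<\beta_c$,
\[
G(0,x)\leq G^\infty_\beta(0,x)+\frac{C}{(\beta_c-\beta)\,n},
\]
and there is $c_*>0$ such that $\chi\gtrsim n^{1/2}$ at $\beta_*=\beta_c-c_*n^{-1/2}$.
\end{enumerate}
The upper bound in (c) degenerates at $\beta_c$. We reach the critical point itself by means of the inequality $m_L\leq m_\infty$, which is Lemma \ref{lem:cover}.

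\begin{proposition}\label{prop:ex}
For every $d\geq5$ and $a\geq0$, Assumptions \ref{ass} hold uniformly over $\beta\in[\beta_c-an^{-1/2},\beta_c]$.
\end{proposition}

\begin{proof}
i) The function $1/\chi$ is decreasing in $\beta$, and is $2d$-Lipschitz by (\ref{eq:leb2}). Thus (c) gives $\chi\gtrsim n^{1/2}$ on the whole interval. By Lemma \ref{lem:cover} and (a),
\[
\frac{d}{dh}\log\langle e^{hM}\rangle=n\,m_L(\beta,h)\leq n\,m_\infty(\beta_c,h)\leq Cnh^{1/3},
\]
and integration gives the exponential bound.

ii) By monotonicity it suffices to treat $\beta=\beta_c$. Taking $h=n^{-3/4}$ in (i) and using the symmetry of $M$, we get $\langle M^2\rangle\lesssim n^{3/2}$, that is $\chi\lesssim n^{1/2}$. By Parseval's identity and (\ref{eq:gd}),
\[
\Bub\lesssim\frac{\chi^2}{n}+\frac1n\sum_{k\neq0}|k|^{-4}\lesssim1 .
\]
The same bound holds at smaller $\beta$. By (\ref{eq:leb2}), $G(x,y)$ therefore increases by $\mathcal O(n^{-1/2})$ between $\beta_c-n^{-1/2}$ and $\beta_c$. At $\beta_c-n^{-1/2}$ the required bound follows from (b) and (c).

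iii) The ball $B_r(x)$ is a copy of a box in $\Z^d$, and we take $x=0$. Let $\beta'=\beta_c-(c_0/5\ell)^2$. This is smaller than $\beta$, because $\ell\leq L$ and $d>4$. By (b), $G^\infty_{\beta'}(0,y)\gtrsim\ell^{2-d}$ for $|y|\leq5\ell$. Now decrease the couplings of the edges $uv$ leaving the box from $\beta'$ to zero. By (\ref{eq:leb}), Griffiths' inequality and (b), the two-point function decreases by at most
\[
\beta'\sum_{uv}\big(G^\infty_{\beta'}(0,u)+G^\infty_{\beta'}(0,v)\big)\lesssim r^{d-1}e^{-cr/\ell}=o(\ell^{2-d}).
\]
This proves (iii) at $\beta'$, and hence at $\beta$.
\end{proof}

\section{Conclusions}\label{sec:con}
We have shown that the Swendsen--Wang sampler for the critical Ising model slows down polynomially on tori of every dimension $d\geq5$. For $d\geq6$ it is, up to logarithms, at least as slow as on the complete graph with the same number of vertices. The cause is not a divergent specific heat. It is that the bonds almost determine the amplitude of the magnetization, in the same way that a Gaussian field determines its prior amplitude in \cite{ABPS14}.

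Several questions remain. We have not proved a matching upper bound, and we have not tried to optimize the logarithmic factors. We do not expect the exponent $5/12$ to be sharp. The loss in dimension five arises in (\ref{eq:pot}), where the sum over scales is dominated by the largest scale. For $d=4$ the length $\ell$ would exceed the side of the torus, and our argument gives nothing for $d\leq4$. On the other hand, Lemma \ref{lem:mart} uses no property of the temperature or of the dimension, so it may be useful in those cases too.

\section{Appendix}\label{sec:app}
Subsection \ref{ssec:thm} derives Theorem \ref{thm:main} from Lemma \ref{lem:main}, which is proved in subsection \ref{ssec:lem}. That proof rests on two estimates for the spins outside a cluster, given in subsection \ref{ssec:out}. Subsection \ref{ssec:tech} contains two lemmas on random currents.

\subsection{Proof of Theorem \ref{thm:main}}\label{ssec:thm}
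\begin{proof}
By Proposition \ref{prop:ex} we may work under Assumptions \ref{ass}. We apply (\ref{eq:var}) with
\[
f=(M^2-\varepsilon n^{3/2})_+ ,
\]
where $\varepsilon>0$ is a constant chosen next.

\emph{Covariances.} By (\ref{eq:leb2}), (\ref{eq:ag}), (\ref{eq:chiB}) and Assumption \ref{ass}(i),
\[
\Var(\En)\leq Cn,\qquad\Cov(M^2,\En)=n\,\partial_\beta\chi\geq cn^2 .
\]
Since $0\leq M^2-f\leq\varepsilon n^{3/2}$, we have $|\Cov(M^2-f,\En)|\leq\varepsilon C^{1/2}n^2$. We fix $\varepsilon$ so small that
\[
\Cov(f,\En)\gtrsim n^2 .
\]
Both $f$ and $M^2-f$ are nondecreasing functions of $M^2$, so their covariance is nonnegative. Therefore
\[
\Cov(f,M^2)\geq\Var(f)\geq\frac{\Cov(f,\En)^2}{\Var(\En)}\gtrsim n^3 .
\]
Assumption \ref{ass}(i) with $h=n^{-3/4}$ gives $\Var(M^2)\leq\langle M^4\rangle\lesssim n^3$. Thus
\begin{equation}\label{eq:cov}
\frac{\Cov(f,g)^2}{\Var(g)}\gtrsim n^3\qquad\text{for }g=\En\text{ and }g=M^2 .
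\end{equation}

\emph{Size of one step.} Given $\omega$, write $M=\eta|C_1|+R$, where $\eta$ is the sign of $C_1$. Then $R$ is a sum of independent symmetric signs with weights $|C_j|$, $j\geq2$, and is independent of $\eta$. In particular $\E[R^2|\omega]=W$ and $\E[R^4|\omega]\leq3W^2$. Since $f$ is a $1$-Lipschitz function of $M^2$,
\[
\Var(f|\omega)\leq\E\big[(M^2-|C_1|^2)^2\,\big|\,\omega\big]\leq4|C_1|^2W+3W^2\leq4SW .
\]
By Lemma \ref{lem:main}, the event $\mathcal G\cap\{|C_1|\geq s\}$ therefore contributes $\lessapprox\kappa n^{11/4}$ to $\D(f)$.

On $\mathcal G\cap\{|C_1|<s\}$, Hoeffding's inequality and Lemma \ref{lem:main}(i) give
\[
\Prob(f\neq0|\omega)\leq2\exp\Big(-\frac{\varepsilon n^{3/2}}{2S}\Big)\leq2e^{-c\log^2n}.
\]
As $f\leq n^2$, this event contributes $o(1)$, and $\mathcal G^c$ contributes $\mathcal O(n)$. Altogether
\[
\D(f)\lessapprox\kappa\,n^{11/4}.
\]
Together with (\ref{eq:var}) and (\ref{eq:cov}), this bounds each of the three times from below by $c\,n^{1/4}/(\kappa\log^Cn)$. Finally, $n^{1/4}/\kappa$ equals $L^{d/4}$ for $d\geq6$, and equals $n^{1/12}=L^{5/12}$ for $d=5$.
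\end{proof}

\subsection{Proof of Lemma \ref{lem:main}}\label{ssec:lem}
Call a set $A\subset\T$ \emph{regular} if, for all $x\in\T$ and all integers $1\leq\rho\leq\ell$,
\begin{equation}\label{eq:reg}
|A\cap B_\ell(x)|\geq\frac{s}{n}\,\ell^d,\qquad|A\cap B_\rho(x)|\leq\rho^{(d+2)/2}(\log n)^{2d}.
\end{equation}

\begin{proof}
\emph{Sizes of the clusters.} Averaging over the signs of the clusters and using Assumption \ref{ass}(i) with $h=1/s$, we get
\[
\E\prod_j\cosh(|C_j|/s)=\langle e^{M/s}\rangle\leq\exp(C\log^4n).
\]
By Markov's inequality, there is an event $\mathcal G$ of probability at least $1-n^{-3}$ on which $\sum_j\log\cosh(|C_j|/s)\lesssim\log^4n$. Since $\log\cosh t\geq\frac13\min(t,t^2)$ for $t\geq0$, on $\mathcal G$ we have
\begin{equation}\label{eq:sizes}
\sum_{|C_j|<s}|C_j|^2\lesssim\frac{n^{3/2}}{\log^2n},\qquad\sum_{|C_j|\geq s}|C_j|\lesssim n^{3/4}\log n .
\end{equation}
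This proves part (i).

\emph{Large clusters are regular.} Let $B=B_\rho(x)$ with $1\leq\rho\leq\ell$, and let $v=1_B-|B|/n$. We split the Fourier sum at $|k|=1/\rho$, using $|\widehat{1_B}|\leq|B|$ for the low frequencies and Parseval's identity for the high ones:
\[
v\cdot(-\Delta)^{-1}v\lesssim\frac{|B|^2}{n}\sum_{0<|k|\leq1/\rho}|k|^{-2}+\rho^2|B|\lesssim\rho^{d+2}.
\]
By (\ref{eq:gd}), it follows that $\Prob(|v\cdot\sigma|\geq t)\leq2\exp(-ct^2/\rho^{d+2})$.

Write $v(A)=\sum_{y\in A}v_y$. Suppose that $\omega$ has a cluster with $|v(C_j)|\geq t$. Whatever the signs of the other clusters, at least one of the two signs of $C_j$ gives $|v\cdot\sigma|\geq t$. Hence
\[
\Prob\big(\max_j|v(C_j)|\geq t\big)\leq2\,\Prob(|v\cdot\sigma|\geq t).
\]
Take $t=C\rho^{(d+2)/2}(\log n)^{1/2}$ with $C$ large, and take a union bound over the at most $n^2$ balls. Outside an event of probability $\mathcal O(n^{-3})$, we then have
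\begin{equation}\label{eq:equi}
\Big|\,|C_j\cap B_\rho(x)|-\frac{(2\rho+1)^d}{n}|C_j|\,\Big|\lesssim\rho^{(d+2)/2}(\log n)^{1/2}\qquad\text{for all }j,\ x,\ 1\leq\rho\leq\ell .
\end{equation}

Suppose that (\ref{eq:sizes}) and (\ref{eq:equi}) hold and that $|C_1|\geq s$. Since $d\geq5$,
\[
\frac sn\,\ell^{(d-2)/2}\geq(\log n)^{3(d-2)/2-3}\geq(\log n)^{3/2}.
\]
Thus for $\rho=\ell$ the error in (\ref{eq:equi}) is $o(s\ell^d/n)$, and $C_1$ satisfies the first condition in (\ref{eq:reg}). For $\rho\leq\ell$, (\ref{eq:sizes}) gives
\[
\frac{\rho^d|C_1|}{n}\lesssim\rho^{(d+2)/2}\,\ell^{(d-2)/2}n^{-1/4}\log n\lesssim\rho^{(d+2)/2}(\log n)^{3d/2-2},
\]
so it satisfies the second condition too. We conclude that
\begin{equation}\label{eq:irreg}
\Prob\big(|C_1|\geq s,\ C_1\text{ is not regular}\big)\lesssim n^{-3}.
\end{equation}

\emph{The remaining clusters.} Let $A$ be regular. We apply Lemma \ref{lem:har} twice, using that $K_A$ is symmetric and that $\one$ and $b_A$ have nonnegative entries:
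\[
\one\cdot K_A\one\lessapprox\kappa^{1/2}n^{1/4}\,b_A\cdot K_A\one\lessapprox\kappa\,n^{1/2}\,b_A\cdot K_Ab_A .
\]
By the Markov property, the conditional expectation of $\sum_{C_j\neq C(x)}|C_j|^2$ given $C(x)=A$ is $\one\cdot K_A\one$. Hence, by Lemma \ref{lem:mart} and (\ref{eq:chiB}),
\begin{align*}
s\,\E\big[W1_{\{|C_1|\geq s,\ C_1\text{ regular}\}}\big]
&\leq\sum_{x\in\T}\E\Big[1_{\{C(x)\text{ regular}\}}\sum_{C_j\neq C(x)}|C_j|^2\Big]\\
&\lessapprox\kappa\,n^{1/2}\sum_{x\in\T}\E\big[b_{C(x)}\cdot K_{C(x)}b_{C(x)}\big]
\lesssim\kappa\,n^{3/2}\chi\lesssim\kappa\,n^2 .
\end{align*}
We divide by $s$. Since $W\leq n^2$, the event in (\ref{eq:irreg}) contributes only $\mathcal O(n^{-1})$, and part (ii) follows.
\end{proof}

\subsection{The spins outside a cluster}\label{ssec:out}
The quantity $b_A\cdot K_Ab_A$ is the variance of $\sum_{y\notin A}b_A(y)\sigma_y$ in the Ising model on $\T\setminus A$. Our first estimate bounds it using the non-centered variables.

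\begin{lemma}\label{lem:mart}
For every $\beta>0$ and $x\in\T$,
\[
\E\big[b_{C(x)}\cdot K_{C(x)}b_{C(x)}\big]\leq\frac{8d(1-p)}{p}\,\chi .
\]
\end{lemma}

\begin{proof}
Write $A=C(x)$, let $E(A)$ be the set of edges with at least one endpoint in $A$, and define
\[
X=\sum_{uv\in E(A)}\big(\omega_{uv}-p\,1_{\{\sigma_u=\sigma_v\}}\big)=\sum_{uv\in E(A)}1_{\{\sigma_u=\sigma_v\}}(\xi_{uv}-p).
\]
Condition on $\sigma$ and explore the cluster of $x$ as follows. At each step, reveal $\xi_e$ for the first unrevealed edge $e$, in a fixed order, which touches the part of the cluster found so far. The exploration reveals exactly the edges of $E(A)$. Since $\xi$ is independent of $\sigma$, the variable $X$ is the final value of a martingale whose increments have conditional variance at most $p(1-p)$. Therefore
\[
\E X^2\leq p(1-p)\,\E|E(A)|\leq2d\,p(1-p)\,\chi .
\]

Now let $\mathcal F$ be generated by $A$, $\sigma_x$ and the values of $\omega$ on $E(A)$. An edge with both endpoints in $A$ makes an $\mathcal F$-measurable contribution to $X$. An edge from $A$ to a site $y\notin A$ is closed, and contributes $-\frac p2(1+\sigma_x\sigma_y)$. Thus
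\[
X=X_0-\frac p2\,\sigma_x\sum_{y\notin A}b_A(y)\sigma_y
\]
with $X_0$ measurable with respect to $\mathcal F$. By the Markov property, $\Var(X|\mathcal F)=\frac{p^2}4\,b_A\cdot K_Ab_A$. The result follows from $\E\Var(X|\mathcal F)\leq\E X^2$.
\end{proof}

The second estimate is deterministic. It compares the spins adjacent to a regular set with all the spins outside it.

\begin{lemma}\label{lem:har}
Under Assumptions \ref{ass}, uniformly over regular sets $A$ and sites $w\in\T$,
\[
(K_A\one)(w)\lessapprox\kappa^{1/2}n^{1/4}\,(K_Ab_A)(w).
\]
\end{lemma}

\begin{proof}
Both sides vanish for $w\in A$, so let $w\notin A$. Fix $o\in\T$, let $e_1$ be the first coordinate vector, and set
\[
B=B_\ell(o),\qquad Y=B_\ell(o+3\ell e_1),\qquad H=(\T\setminus A)\cup B_{r+\ell}(o).
\]
Thus $H$ is obtained by restoring the sites of $A$ near $o$. It contains $B$ and $Y$, and $K_A\leq G_H\leq G$.

\emph{A Harnack inequality in $H$.} Let $z\in B$ and $y,y'\in Y$. We have $\ell\leq|z-y|\leq5\ell$ and $B_r(z)\subset H$. Assumptions \ref{ass}(ii) and (iii), together with $n^{-1/2}\lessapprox\ell^{2-d}$, give
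\[
\ell^{2-d}\lesssim G_H(z,y)\lessapprox\ell^{2-d},\qquad\sum_{y\in Y}G_H(y,y')\lessapprox\ell^2 .
\]
Put $\Sigma=\sum_{y\in Y}G_H(y,w)$. Inserting these bounds in Lemma \ref{lem:cs}, we obtain
\[
(\ell^{2-d}\Sigma)^2\lessapprox G_H(z,w)\,\ell^{4-d}\,\Sigma .
\]
Consequently,
\begin{equation}\label{eq:harnack}
\ell^{-d}\sum_{y\in Y}K_A(y,w)\leq\ell^{-d}\,\Sigma\lessapprox G_H(z,w)\qquad\text{for every }z\in B .
\end{equation}

\emph{The potential of $A\cap B$.} Let $v\in\T$. We group the sites $z\in A\cap B$ with $|z-v|\leq\ell/2$ into dyadic annuli around $v$. For the remaining sites we use $G(v,z)\lessapprox\ell^{2-d}$. By Assumption \ref{ass}(ii) and the second condition in (\ref{eq:reg}),
\begin{equation}\label{eq:pot}
\sum_{z\in A\cap B}G(v,z)\lessapprox\sum_{\rho=1,2,4,\dots;\ \rho\leq\ell}\rho^{(6-d)/2}+\ell^{(6-d)/2}\lessapprox\kappa^{1/2}.
\end{equation}
Indeed, each of the $\mathcal O(\log n)$ terms is at most one if $d\geq6$, and at most $\ell^{1/2}\lessapprox n^{1/12}$ if $d=5$.

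\emph{Removing the restored sites.} Apply (\ref{eq:sl}) with $U=\T\setminus A$, so that $H\setminus U=A\cap B_{r+\ell}(o)$. Summing over $z\in A\cap B$ and using (\ref{eq:pot}), we get
\[
\sum_{z\in A\cap B}G_H(w,z)\lessapprox\kappa^{1/2}\sum_{x\in B_{r+\ell+1}(o)}K_A(w,x)\,b_A(x).
\]
We bound the left hand side from below using (\ref{eq:harnack}) and the first condition in (\ref{eq:reg}):
\[
\frac sn\sum_{y\in B_\ell(o+3\ell e_1)}K_A(w,y)\lessapprox\kappa^{1/2}\sum_{x\in B_{r+\ell+1}(o)}K_A(w,x)\,b_A(x).
\]
Finally, sum over $o\in\T$. Each $y$ is counted $(2\ell+1)^d$ times on the left, and each $x$ is counted $(2r+2\ell+3)^d\lessapprox\ell^d$ times on the right. Since $n/s\lessapprox n^{1/4}$, the claim follows.
\end{proof}

\subsection{Technical lemmas}\label{ssec:tech}
We recall the random current representation, \cite{Ai82}. On a finite graph with couplings $J_e\geq0$, a current $\bn$ assigns a nonnegative integer to each edge and has weight $\prod_eJ_e^{\bn_e}/\bn_e!$. Its sources $\partial\bn$ are the vertices at which the incident values have an odd sum. Let $Z^X$ be the total weight of the currents with $\partial\bn=X$, and write $xy$ for $\{x\}\triangle\{y\}$. Then $\langle\sigma_x\sigma_y\rangle=Z^{xy}/Z^\emptyset$.

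Let $Q^{X,X'}$ be the measure on pairs of currents with sources $X$ and $X'$ given by the product of the weights divided by $(Z^\emptyset)^2$. Write $x\leftrightarrow y$ if $x$ and $y$ are joined by edges on which $\bn_1+\bn_2>0$. The switching lemma states that, for every event $\mathcal A$ depending on $\bn_1+\bn_2$,
\[
Q^{X,X'}(\mathcal A,\ x\leftrightarrow y)=Q^{X\triangle xy,\,X'\triangle xy}(\mathcal A,\ x\leftrightarrow y).
\]

The moment bound (\ref{eq:two}) below is from the appendix of \cite{ADC21}. We include a proof since we need it on arbitrary subgraphs.

\begin{lemma}\label{lem:cs}
Let $Y\subset H\subset\T$ and $z,w\in H$. Then
\[
\Big(\sum_{y\in Y}G_H(z,y)G_H(y,w)\Big)^2\leq2\,G_H(z,w)\sum_{y,y'\in Y}G_H(z,y)\,G_H(y,y')\,G_H(y',w).
\]
\end{lemma}

\begin{proof}
We work with currents on $H$ and write $\Gamma=G_H$. The measure $Q^{zw,\emptyset}$ has total mass $\Gamma(z,w)$, and switching gives
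\begin{equation}\label{eq:one}
Q^{zw,\emptyset}(z\leftrightarrow y)=\Gamma(z,y)\Gamma(y,w).
\end{equation}

Fix $y'$, let $\mathcal C$ be the component of $y'$ for the relation $\leftrightarrow$, and put $\Gamma'=G_{H\setminus\mathcal C}$, so that $0\leq\Gamma'\leq\Gamma$. Given $\mathcal C$, the two currents vanish on the edges leaving it, and their weights factorize between $\mathcal C$ and its complement. Denoting expectation under the probability measure $Q^{\emptyset,\emptyset}$ by $E$, we thus have
\[
Q^{uv,\emptyset}(u\not\leftrightarrow y')=E\,\Gamma'(u,v),\qquad Q^{yw,zy}(y\not\leftrightarrow y')=E\big[\Gamma'(z,y)\Gamma'(y,w)\big].
\]
The first identity and (\ref{eq:one}) give $E[\Gamma(u,v)-\Gamma'(u,v)]=\Gamma(u,y')\Gamma(y',v)$. Switching and the second identity then give
\begin{align}
Q^{zw,\emptyset}(z\leftrightarrow y,\ z\leftrightarrow y')&=Q^{yw,zy}(y\leftrightarrow y')=E\big[\Gamma(z,y)\Gamma(y,w)-\Gamma'(z,y)\Gamma'(y,w)\big]\notag\\
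&\leq\Gamma(z,y)\,E[\Gamma(y,w)-\Gamma'(y,w)]+\Gamma(y,w)\,E[\Gamma(z,y)-\Gamma'(z,y)]\notag\\
&=\Gamma(z,y)\Gamma(y,y')\Gamma(y',w)+\Gamma(z,y')\Gamma(y',y)\Gamma(y,w).\label{eq:two}
\end{align}
Let $N$ be the number of $y\in Y$ with $z\leftrightarrow y$. The lemma follows from (\ref{eq:one}), (\ref{eq:two}) and the Cauchy--Schwarz inequality
\[
\Big(\int N\,dQ^{zw,\emptyset}\Big)^2\leq\Gamma(z,w)\int N^2\,dQ^{zw,\emptyset}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:cover}
For all $\beta,h>0$ and $L\geq3$, we have $m_L(\beta,h)\leq m_\infty(\beta,h)$.
\end{lemma}

\begin{proof}
We show that $m_L\leq m_{kL}$ for every integer $k\geq1$. This suffices: $m_{kL}$ is at most the magnetization at the centre of any smaller box with plus boundary conditions, and the latter converges to $m_\infty$ as the box grows.

Let $\widetilde\T$ be the torus of side $kL$. Add to each torus a vertex $\gh$, joined to every site by an edge with coupling $h$. The projection $\pi:\widetilde\T\to\T$ extends to $\gh$ and to the edges, and it preserves couplings. Fix $\tilde o\in\widetilde\T$ and let $o=\pi\tilde o$. Since $m_L=Z^{o\gh}/Z^\emptyset$ and $m_{kL}=\widetilde Z^{\tilde o\gh}/\widetilde Z^\emptyset$, we need to prove that
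\begin{equation}\label{eq:cover}
Z^{o\gh}\,\widetilde Z^\emptyset\leq Z^\emptyset\,\widetilde Z^{\tilde o\gh}.
\end{equation}

Given currents $\bn_1$ on $\T\cup\{\gh\}$ and $\bn_2$ on $\widetilde\T\cup\{\gh\}$, we explore the larger graph starting from $V=\{\tilde o\}$. An edge $e$ is available if it has an endpoint in $V$ and no edge with projection $\pi e$ has been examined. At each step we examine the first available edge $e$, in a fixed order, and record
\[
N_e=\bn_1(\pi e)+\bn_2(e).
\]
If $N_e>0$, both endpoints of $e$ are included in $V$. We stop when $\gh\in V$ or when no edge is available.

If $\partial\bn_1=\{o,\gh\}$, the exploration reaches $\gh$. Otherwise, at the end every edge touching $\pi V$ would have an examined lift. No edge with $\bn_1>0$ could then leave $\pi V$. This is impossible, since $\pi V$ would contain exactly one source of $\bn_1$.

Group the pairs $(\bn_1,\bn_2)$ into classes according to the record of the exploration, the values of $\bn_1$ on the edges with no examined lift, and the values of $\bn_2$ on the unexamined edges. The examined edges have distinct projections, and the exploration depends only on the recorded sums. Within a class, the numbers $j_e=\bn_1(\pi e)$ for examined $e$ therefore range freely over $\{0,\dots,N_e\}$, with weight proportional to $\prod_e\binom{N_e}{j_e}$.

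For a class in which $\gh$ is reached, fix a self-avoiding path $\gamma$ from $\tilde o$ to $\gh$ made of examined edges with $N_e>0$. For each such edge, the even and the odd values of $j_e$ have equal total weight. Reversing the parities of the $j_e$ along $\gamma$ changes $\partial\bn_1$ by $\{o,\gh\}$ and $\partial\bn_2$ by $\{\tilde o,\gh\}$. Hence, within the class, the pairs with sources $(\{o,\gh\},\emptyset)$ and those with sources $(\emptyset,\{\tilde o,\gh\})$ have the same total weight. Summing over these classes gives (\ref{eq:cover}).
\end{proof}

\end{document}
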